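\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage}

\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}

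\begin{document}

\title{Polyhedral functions and the index of a $p$-adic connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
The radii of convergence of an integrable connection on an $n$-dimensional
nonarchimedean polyannulus are recorded by piecewise affine functions
$f_1 \geq \cdots \geq f_m$. We prove that these functions compute de Rham
cohomology. If the connection is elliptic along the boundary of a polytope
$P$, then its cohomology over $P$ is concentrated in degree $n$, and its
dimension is $n!$ times the total Monge--Amp\`ere mass of the $f_i$ on $P$.
This extends Robba's index formula to any number of variables, and the volume
formulas of Kouchnirenko and Adolphson--Sperber to any rank. We also prove
that every connection, elliptic or not, has finite-dimensional cohomology
concentrated in degree $n$ after a generic Kummer twist. No Frobenius
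structure or non-Liouville condition is assumed.
\end{abstract}

\section*{Introduction}

Let $M$ be an integrable connection of rank $m$ on the $p$-adic polyannulus
over a polytope $S \subset \RR^n$. Its subsidiary radii of convergence at
$r \in S$ are numbers $e^{-f_1(r)} \leq \cdots \leq e^{-f_m(r)} \leq 1$.
Kedlaya and Xiao \cite{kx} proved that the functions $m!(f_1 + \cdots + f_i)$
are tropical Laurent polynomials. This is the application for which the
polyhedrality criteria of Kedlaya and Tynan \cite{kt} were designed.

For $n=1$, a principal reason to study these functions is that they compute
the index. By work of Robba \cite{robba} and Young \cite{young}, if $f_m > 0$
at the two ends of an annulus, then the Euler characteristic of $M$ is, up to
sign, the change in the slope of $f_1 + \cdots + f_m$ between the ends. This
formula underlies the index theory on curves of Christol--Mebkhout \cite{cm}
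and Poineau--Pulita \cite{pp}; see \cite{kedlaya-survey} for a survey.

Our aim is to prove the corresponding formula for all $n$. Say that $M$ is
\emph{clean} at $r$ if its solutions have the same radii of convergence at all
points above $r$, and \emph{elliptic} at $r$ if moreover $f_m(r) > 0$. Let $P$
be a polytope in the interior of $S$. Our main result
(Theorem~\ref{T:elliptic}) is that if $M$ is elliptic near $\partial P$, then
\[
H^i(P,M) = 0 \quad (i \neq n), \qquad
\dim H^n(P,M) = n! \sum_{i=1}^m \MA(f_i)(P).
\]
Here $\MA$ is the real Monge--Ampère operator, extended to differences of
convex functions. Nothing is assumed about $M$ over the rest of $P$. We obtain
this from two theorems on the twist of $M$ by
$t_1^{\lambda_1} \cdots t_n^{\lambda_n}$, with $\lambda$ generic of a given
size. The first (Theorem~\ref{T:generic}) holds for every $M$. It says that the
twisted cohomology is finite-dimensional, lies in degree $n$, and is a sum of
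contributions from finitely many points of $P$. The second
(Theorem~\ref{T:twisted}) computes its dimension when $M$ is clean near
$\partial P$. Together they bound this dimension for every $M$
(Corollary~\ref{C:bound}). An exact formula requires some hypothesis like
cleanness, because the $f_i$ do not determine the dimension in general
(Remark~\ref{R:needed}).

The index formulas in several variables that we know of concern more special
objects. Those of Kouchnirenko \cite{kouch} and Adolphson--Sperber \cite{as}
treat the exponential of a nondegenerate polynomial. Berthelot's formula
\cite{berthelot} requires a Frobenius structure and is stated in terms of a
characteristic cycle. The closest analogues of our formula are those of Kato
\cite{kato} and Xiao \cite{xiao-clean} for clean algebraic connections in
characteristic zero, and that of Saito \cite{saito} for $\ell$-adic sheaves; we
borrow the word ``clean'' from this literature. Theorem~\ref{T:generic} is an
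analogue of the generic vanishing theorems on algebraic tori of
Loeser--Sabbah \cite{ls} and Gabber--Loeser \cite{gl}.

The proof varies the size of $\lambda$. A Frobenius pushforward makes this
size greater than $1$, and then the relevant differential operators commute to
leading order. At a clean point, the local index becomes the degree of a map of
varieties over the residue field, which toric intersection theory identifies
with a Monge--Amp\`ere mass. Both sides of the twisted formula change only when
mass crosses $\partial P$, where they agree, and both vanish for large
$\lambda$.

\section{Monge--Amp\`ere measures}

\begin{notation}
A \emph{polytope} is a nonempty bounded subset of $\RR^n$ defined by finitely
many inequalities $\ell \geq 0$, where each $\ell$ is affine with integer slope
and real constant term. Interiors and boundaries are taken in $\RR^n$, and we
put $P_\epsilon = P + [-\epsilon,\epsilon]^n$. Fix $n \geq 1$ and a polytope $S$
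with nonempty interior. The letter $P$ always denotes a polytope contained in
$\inte(S)$.
\end{notation}

\begin{defn}
As in \cite{kt}, a function on $S$ is \emph{transintegral polyhedral} if it is
the maximum of finitely many affine functions with integer slopes. We call a
$\QQ$-linear combination $f$ of such functions \emph{piecewise affine}, and
write $f'(r,v)$ for its derivative at $r$ in the direction $v$. Piecewise
affine functions are stable under $\max$ and $\min$.
\end{defn}

\begin{defn}
For $f$ convex, the measure $\MA(f)$ on $\inte(S)$ assigns to a Borel set the
volume of the set of subgradients of $f$ at its points. It depends weakly
continuously on $f$, and $\MA(\sum a_i f_i)$ is a homogeneous polynomial of
degree $n$ in $a_i \geq 0$ (see \cite{pr}). Allowing negative $a_i$ defines
$\MA(f)$ for piecewise affine $f$, as a finite signed sum of point masses.

These masses are intersection numbers. Put $g = f'(r,\cdot)$, and choose a
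projective toric variety, with torus coordinates $t_1,\dots,t_n$, such that $g$
is linear on each cone of the fan. Let $D_g$ be the invariant $\QQ$-Cartier
divisor whose order along any divisorial valuation $w$ is $g(w(t))$, where
$w(t) = (w(t_1),\dots,w(t_n))$. By \cite[\S 5.4]{fulton},
\begin{equation} \label{eq:toric}
n! \MA(f)(\{r\}) = (D_g^n).
\end{equation}
\end{defn}

The next lemma is an algebraic form of the valuation property of the
Monge--Amp\`ere operator, due to B\l ocki \cite{blocki} and Alesker
\cite{alesker}.

\begin{lemma} \label{L:sort}
Let $D_1,\dots,D_e$ and $D'_1,\dots,D'_e$ be $\QQ$-Cartier divisors on a normal
projective variety of dimension $n$. Suppose that the two lists have the same
multiset of orders along every divisorial valuation. Then
$\sum_i (D_i^n) = \sum_i (D_i'^n)$.
\end{lemma}
\begin{proof}
We may assume that the divisors are Cartier. Given two Cartier divisors
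$D,D'$, pass to the normalized blowup of $\cO(-D) + \cO(-D')$. There we have
$D = C+A$ and $D' = C+A'$, with $A,A'$ effective and disjoint. Along every
valuation, $C$ and $C+A+A'$ have respectively the smaller and the larger of the
orders of $D$ and $D'$. Since $A \cdot A' = 0$,
\[
(D^n) + (D'^n) = (C^n) + ((C+A+A')^n).
\]
By finitely many such exchanges we can sort each list without changing its sum
of self-intersections. The two sorted lists coincide on a common model.
\end{proof}

\begin{cor} \label{C:sort}
For piecewise affine functions $f_1,\dots,f_e$, the measure $\sum_i \MA(f_i)$
depends only on the multisets $\{f_1(r),\dots,f_e(r)\}$ for $r \in S$.
\end{cor}
\begin{proof}
These determine the multisets $\{f_i'(r,v)\}_i$, so we may apply
\eqref{eq:toric} and Lemma~\ref{L:sort}.
\end{proof}

\begin{lemma} \label{L:boundary}
For $f$ piecewise affine, $\MA(f)(P)$ depends only on the restriction of $f$ to
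a neighborhood of $\partial P$.
\end{lemma}
\begin{proof}
Any two piecewise affine functions can be written as $F_1 - G$ and $F_2 - G$
with $F_1,F_2,G$ convex. By polarization we may thus assume that $f$ is convex.
A linear functional $u$ then fails to be a subgradient at any point of $P$ if
and only if there are points outside $P$, arbitrarily close to $P$, at which
$f-u$ is less than $\min_{\partial P}(f-u)$.
\end{proof}

\begin{defn} \label{D:mu}
Let $f_1 \geq \cdots \geq f_m \geq 0$ be piecewise affine functions whose
partial sums $F_i = f_1 + \cdots + f_i$ are convex. For $\sigma \geq 0$, put
\[
\mu_\sigma = n! \sum_{i=1}^m \MA(\max\{f_i,\sigma\}).
\]
The partial sums of the functions $\max\{f_i,\sigma\}$ are the convex functions
$F_{i,\sigma} = \max_{0 \leq l \leq i} \{F_l + (i-l)\sigma\}$.
A \emph{$\sigma$-vertex} is one of the finitely many atoms of
$\MA(\sum_i F_{i,\sigma})$.
\end{defn}

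\begin{lemma} \label{L:mu constant}
If $\partial P$ contains no $\sigma$-vertex, then $\mu_\tau(P) = \mu_\sigma(P)$
for all $\tau$ near $\sigma$.
\end{lemma}
\begin{proof}
By polarization, it is enough to consider $\MA(G_\tau)(P)$, where $G_\tau$ is a
fixed combination of the $F_{i,\tau}$ with nonnegative integer coefficients.
This quantity is continuous at $\sigma$ because $\MA(G_\sigma)(\partial P) = 0$.
It takes values in a discrete set because the slopes of $G_\tau$ lie in a fixed
lattice.
\end{proof}

\section{Connections on polyannuli}

\begin{notation}
Let $K$ be a field of characteristic zero, complete for a nontrivial
nonarchimedean absolute value. Write $\cO$, $\gm$, $k$ for its valuation ring,
maximal ideal and residue field, and $p$ for the characteristic of $k$. Put
$\omega = |p|^{1/(p-1)}$ if $p>0$ and $\omega = 1$ if $p=0$, and put
$\kappa = -\log \omega$. A superscript $\circ$ denotes a unit ball, and a bar
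denotes reduction modulo $\gm$.

For a polytope $Q$ and $u \in \ZZ^n$, put
$|t^u|_Q = \max_{r \in Q} e^{-u \cdot r}$. Let $R(Q)$ be the affinoid algebra
of Laurent series $g = \sum g_u t^u$ with $|g_u||t^u|_Q \to 0$, normed by
$|g|_Q = \max_u |g_u||t^u|_Q$. We write $r$ for the polytope $\{r\}$.
Put $\theta_j = t_j\, \partial/\partial t_j$.
\end{notation}

\begin{hypothesis}
From now on, $M$ is a free $R(S)$-module of rank $m$ with an integrable
connection, that is, with commuting actions of $\theta_1,\dots,\theta_n$
satisfying the Leibniz rule. Put $M(P) = M \otimes_{R(S)} R(P)$.
\end{hypothesis}

\begin{defn}
A \emph{point above} $r \in S$ is a tuple $x \in L^n$ with $|x_j| = e^{-r_j}$,
where $L$ is any complete extension of $K$. For $\delta \geq 0$, let
$U(x,\delta)$ be the open polydisc over $L$ defined by
$|t_j/x_j - 1| < e^{-\delta}$ for all $j$. Define
$f_1(x) \geq \cdots \geq f_m(x) \geq 0$ by requiring that, for all $\delta$,
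the space of horizontal sections of $M$ on $U(x,\delta)$ have dimension
$\#\{i: f_i(x) \leq \delta\}$.

Let $E_r$ be the completion of $K(t_1,\dots,t_n)$ for $|\cdot|_r$. Put
$f_i(r) = f_i(x)$, where $x$ is the generic point $(t_1,\dots,t_n) \in E_r^n$.
The numbers $e^{-f_i(r)}$ are the intrinsic subsidiary radii of \cite{kt, kx}.
By \cite[Theorem~3.3.9]{kx}, the functions $m!(f_1 + \cdots + f_i)$ on $S$ are
transintegral polyhedral. Hence Definition~\ref{D:mu} attaches measures
$\mu_\sigma$ to $M$.
\end{defn}

\begin{defn}
We say that $M$ is \emph{clean} at $r$ if $f_i(x) = f_i(r)$ for all $i$ and all
points $x$ above $r$. It is \emph{elliptic} at $r$ if in addition $f_m(r) > 0$.
For $n=1$, every $M$ is clean outside a finite set \cite{pulita}. Examples for
general $n$ appear in Section~\ref{S:applications}.
\end{defn}

\begin{defn}
Let $B$ be a commutative Banach $K$-algebra with chosen elements
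$\lambda_1,\dots,\lambda_n$. Let $C(P,B)$ be the Koszul complex, in degrees
$0,\dots,n$, of the operators $\theta_j - \lambda_j$ on $B \hot_K M(P)$.
This is the de Rham complex of the twist of $M$ by $t^{-\lambda}$.
For $B = K$ and $\lambda = 0$, its cohomology is the de Rham cohomology
$H^*(P,M)$.

Let $\cH_\rho$ be the completion of $K(\lambda_1,\dots,\lambda_n)$ for the
Gauss norm $\eta_\rho$ with all $|\lambda_j| = \rho$. Write $H^*_\rho(P,M)$ for
the cohomology of $C(P,\cH_\rho)$; its dimension is taken over $\cH_\rho$.
We call $\rho$ \emph{admissible} if $\rho > 1$, or if $p>0$ and $\rho > 0$.

For $\rho > 1$, put $\sigma(\rho) = \log(\rho/\omega)$. If $p>0$, put
$\psi(s) = \min\{ps, s + (p-1)\kappa\}$, and extend $\sigma$ to all $\rho>0$ by
the rule $\sigma(\rho/|p|) = \psi(\sigma(\rho))$, which already holds for
$\rho>1$.
\end{defn}

\begin{remark} \label{R:extend}
Completed extension of the base field preserves kernels, and preserves and
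reflects strictness of maps of Banach spaces \cite{gruson}. It therefore
affects neither the hypotheses nor the conclusions of our theorems. In all
proofs we assume that $K$ is algebraically closed and that
$|K^\times| = \RR_{>0}$. For $\rho>1$, we write $\pi$ for an element of $K$
with $|\pi| = \rho^{-1}$, and similarly $\pi'$ for $\rho'$.
\end{remark}

The following lemma will let us assume that $\rho > 1$. The use of Frobenius for
this purpose goes back to Christol and Dwork; see
\cite[Chapter~10]{kedlaya-book}.

\begin{lemma} \label{L:frobenius}
Suppose that $p>0$. Let $M'$ be the pushforward of $M$ along
$\varphi: t \mapsto (t_1^p,\dots,t_n^p)$, a free $R(pS)$-module of rank $p^n m$,
and let $\mu'_\sigma$ be its measures.
\begin{enumerate}
\item[(a)]
We have $H^*(pP,M') \cong H^*(P,M)$ and
$H^*_{\rho/|p|}(pP,M') \cong H^*_\rho(P,M)$.
\item[(b)]
The invariants of $M'$ at $pr$ are the numbers $\psi(f_i(r))$, each taken once,
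and the numbers $\psi(\max\{f_i(r),\kappa\})$, each taken $p^n-1$ times.
If $M$ is clean at $r$, then $M'$ is clean at $pr$.
\item[(c)]
For $\sigma \geq 0$, we have $\mu'_{\psi(\sigma)}(pP) = \mu_\sigma(P)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The module $M'$ is $M$ with the operators $\theta_j/p$, which gives (a).

The preimage of $U(\varphi(x),\psi(\delta))$ under $\varphi$ is $U(x,\delta)$ if
$\delta < \kappa$. Otherwise it is the disjoint union of the $p^n$ polydiscs
$U(\zeta x,\delta)$, where $\zeta$ runs over the tuples of $p$-th roots of
unity. If $x$ is generic, or if $M$ is clean at $r$, then
$f_i(\zeta x) = f_i(r)$ for all $\zeta$. Counting horizontal sections gives (b).

For (c), put $f = \max\{f_i,\sigma\}$, $f_- = \min\{f,\kappa\}$ and
$f_+ = \max\{f,\kappa\}$. Then $\psi(f_-) = pf_-$ and
$\psi(f_+) = f_+ + (p-1)\kappa$. Applying Corollary~\ref{C:sort} twice gives
\[
\MA(\psi(f)) + (p^n-1)\MA(\psi(f_+)) = p^n \MA(f_-) + p^n \MA(f_+) = p^n \MA(f).
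\]
Passing from the variable $r$ to $pr$ divides masses by $p^n$. Now sum over $i$,
and use (b) and Corollary~\ref{C:sort}.
\end{proof}

\section{Symbols}

\begin{defn}
Let $A$ be an $\cO$-algebra which is commutative modulo $\pi$, and let $N$ be a
$\pi$-adically complete $A$-module. An element of $A$ is \emph{topologically
nilpotent} on $N$ if some power of it maps $N$ into $\pi N$. If $N$ is finitely
generated, this is equivalent to being nilpotent on $\overline{N}$.
\end{defn}

\begin{lemma} \label{L:split}
With $A$ and $N$ as above, suppose that $a \in A$ and that $a(1-a)$ is
topologically nilpotent on $N$. Then $N$ is the direct sum of the
$A$-submodules
\[
N_0 = \{v: a^l v \to 0\}, \qquad N_1 = \{v: (1-a)^l v \to 0\}.
\]
Moreover, $a$ is topologically nilpotent on $N_0$, and $1-a$ is topologically
nilpotent on $N_1$.
\end{lemma}
\begin{proof}
The iterates of $a$ under $X \mapsto 3X^2 - 2X^3$ converge to an idempotent
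$\cO$-linear operator $e$ on $N$, with $e-a$ topologically nilpotent. Its
kernel is $N_0$ and its image is $N_1$. For $b \in A$, we have
\[
a^l b = \sum_j \binom{l}{j} (\operatorname{ad} a)^j(b)\, a^{l-j},
\qquad (\operatorname{ad} a)^j(b) \in \pi^j A.
\]
So $N_0$ is a submodule, and by symmetry so is $N_1$.
\end{proof}

\begin{notation} \label{N:gauss}
Let $x$ be a point above $r$ with coordinates in $K$, and let $\delta \geq 0$.
Let $E$ be the completion of $K(t)$ for the Gauss norm of radius $e^{-\delta}$
in the variables $t_j/x_j - 1$. Let $y = (t_1,\dots,t_n) \in E^n$ be the
resulting point above $r$. Each $\theta_j$ has norm $e^\delta$ on $E$, and for
$\delta=0$ we have $E = E_r$.

Put $V = M \otimes E$. For $\rho > e^\delta$, let $V^{\leq \rho}$ be the
differential submodule of those $v$ for which the sequence
$((\pi\theta_j)^l v)_{l \geq 0}$ is bounded for each $j$. Let $V^{<\rho}$ be the
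union of the $V^{\leq \rho'}$ for $e^\delta < \rho' < \rho$.
\end{notation}

\begin{remark} \label{R:classical}
We use the following results of Robba and Christol--Dwork, for which see
\cite[\S 1.3]{kx}. Consider a complete field with one derivation $\theta$ of
norm less than $\rho$, and the cyclic differential module $W$ defined by a
twisted polynomial $\Pi$. By the roots of $\Pi$ we mean those of the ordinary
polynomial with the same coefficients. Then $\Pi$ is the product of a factor
accounting for its roots of absolute value at most $\rho$ and a factor
accounting for the others, and $W$ is the direct sum of the two corresponding
cyclic modules. The first summand is $W^{\leq \rho}$. On every constituent of
the second, $\theta$ has spectral radius greater than $\rho$.

Applying this to each $\theta_j$ in turn, we write $V$ as the direct sum of
$V^{\leq \rho}$ and of summands which are of the second kind for some $j$. On
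$U(y,\sigma(\rho))$, Taylor series trivialize $V^{\leq \rho}$. The other
summands have no nonzero horizontal sections there, as one sees by applying
Young's theorem \cite[Theorem~11.9.2]{kedlaya-book} on the $j$-th coordinate
line through $y$. Thus
\begin{equation} \label{eq:young}
\dim V^{\leq \rho} = \#\{i: f_i(y) \leq \sigma(\rho)\}
\qquad (\rho > e^\delta).
\end{equation}
\end{remark}

\begin{defn} \label{D:symbols}
A \emph{stable lattice} in $V^{\leq \rho}$ is a finitely generated
$E^\circ$-submodule $\Lambda$ which spans $V^{\leq \rho}$ and is preserved by
the $\pi\theta_j$. By Remark~\ref{R:classical}, each element of $V^{\leq \rho}$
is killed by a monic polynomial in $\pi\theta_j$ over $E^\circ$. So we may close
up under one $\pi\theta_j$ at a time, and any finite spanning set generates a
stable lattice.

The $\pi\theta_j$ induce commuting $\overline{E}$-linear operators $\xi_j$ on
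$\overline{\Lambda}$. Their nonzero joint eigenvalues, counted with
multiplicity, are the \emph{symbols of level $\rho$}. Each symbol is an
$n$-tuple of elements algebraic over $\overline{E}$. These are essentially
the refined radii of Xiao \cite{xiao-refined}.
\end{defn}

\begin{notation}
Let $c_1,\dots,c_n$ be indeterminates, and put $\theta_c = \sum c_j \theta_j$.
Fix a cyclic vector for $\theta_c$ on $M \otimes (\Frac R(S))(c)$. Let $\Pi$ be
the twisted polynomial of degree $m$ which kills it, scaled to have
coefficients in $R(S)[c]$. Let $E'$ be the completion of $E(c)$ for the Gauss
norm with $|c_j| = 1$. Note that $\Pi$ does not depend on $y$.
\end{notation}

\begin{lemma} \label{L:cyclic}
Let $\rho > e^\delta$, and let $\Lambda$ be a stable lattice in $V^{\leq \rho}$.
\begin{enumerate}
\item[(a)]
Let $a \in E^\circ[\pi\theta_1,\dots,\pi\theta_n]$ reduce to a polynomial in $\xi$
which is $0$ at the origin and $1$ at each symbol. Then the summand
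$\Lambda_0$ given by Lemma~\ref{L:split} spans $V^{<\rho}$. In particular, the
number of symbols is $\#\{i: f_i(y) = \sigma(\rho)\}$.
\item[(b)]
The absolute values greater than $e^\delta$ of the roots of $\Pi$ over $E'$ are
those of the numbers $\omega e^{f_i(y)}$ which are greater than $e^\delta$.
\item[(c)]
Write $\Pi = \sum_l a_l (\pi T)^l$, scaled by an element of $K$ so that
$\max_l |a_l| = 1$ in $E'$. Then $\sum_l \overline{a}_l X^l$ is a scalar multiple
of $\det(X - \sum_j c_j \xi_j)$. In particular, the symbols do not depend on
$\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $\xi_j$ are nilpotent on $\overline{\Lambda}_0$, so
$\Lambda_0 \subseteq V^{<\rho}$. On $\overline{\Lambda}_1$ the operator
$\sum c_j\xi_j$ has nonzero eigenvalues, so $\pi\theta_c$ is an isometry of
$\Lambda_1 \otimes E'$. Hence $\Lambda_1 \cap V^{<\rho} = 0$, which proves (a).

Apply this at each of the finitely many $\rho' > \rho$ at which the filtration
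of $V$ jumps. We find that $V^{\leq \rho}$ has a complement made up of summands
on which $\theta_c$ multiplies norms by some $\rho' > \rho$. So
$(V \otimes E')^{\leq \rho}$, formed using $\theta_c$ alone, equals
$V^{\leq \rho} \otimes E'$. Together with Remark~\ref{R:classical}, this proves
(b).

By Remark~\ref{R:classical} again, $V^{\leq \rho} \otimes E'$ is the cyclic module
defined by a factor of $\Pi$ which is monic and integral in $\pi T$. The other
factor reduces to a constant. This proves (c) with $\Lambda \otimes E'^\circ$
replaced by the lattice spanned by the cyclic basis. It remains to see that any
two $\pi\theta_c$-stable lattices give the same characteristic polynomial.
Let $q$ be an irreducible factor of either polynomial. Choose an integral
polynomial $a$ in $\pi\theta_c$ whose reduction is $0$ modulo $q$ and $1$
modulo all other irreducible factors of both. By Lemma~\ref{L:split}, the
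$q$-primary part of either polynomial has degree $\dim\{v: a^l v \to 0\}$.
\end{proof}

\section{Generic twists}

In this section $M$ is arbitrary.

\begin{theorem} \label{T:generic}
Let $\rho$ be admissible. Then $H^i_\rho(P,M) = 0$ for $i \neq n$, and
\[
\dim H^n_\rho(P,M) = \sum_{r \in P} \dim H^n_\rho(r,M) < \infty.
\]
\end{theorem}

By Lemma~\ref{L:frobenius}, we may assume that $\rho>1$, and we do so for the
rest of this section.

\begin{notation} \label{N:rings}
Let $\cD$ be the ring of differential operators generated by $R(P)^\circ$ and the
$\pi\theta_j$. Then $\cD/\pi$ is the commutative polynomial ring
$(R(P)^\circ/\pi)[\xi_1,\dots,\xi_n]$. It is finitely presented over $\cO/\pi$,
by the Grauert--Remmert finiteness theorem \cite[\S 6.4]{bgr}.

Make $\cE(P) = \cH_\rho \hot R(P)$ into a Banach ring by the rule
$t^u a(\lambda) = a(\lambda-u) t^u$, and embed $\cD$ in $\cE(P)^\circ$ by
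$\theta_j \mapsto \lambda_j$. We have
$|a(\lambda-u) - a(\lambda)| \leq |\pi||a|$. Hence $\cE(P)^\circ/\pi$ is
commutative, and it is the localization of $\cD/\pi$ at the elements of
$(\cO/\pi)[\xi]$ with nonzero image in $k[\xi]$.
\end{notation}

The use of the Raynaud--Gruson theorem in the next lemma follows Ardakov
\cite[\S 4.1]{ardakov}.

\begin{lemma} \label{L:RG}
A finitely generated $\cD$-module without $\cO$-torsion has a resolution by
finite free $\cD$-modules.
\end{lemma}
\begin{proof}
Write the module as $F/J$ with $F$ finite free. It is enough to prove that $J$
is finitely generated. Let $F_l$ be the filtration by order, and put
$J_l = J \cap F_l$. Modulo $\pi$, the Rees ring of $\cD$ is a polynomial ring
over $R(P)^\circ/\pi$. The reduction of $\bigoplus_l F_l/J_l$ modulo $\pi$ is
finitely generated over this ring and flat over $\cO/\pi$. Since $\cO/\pi$ has
only one prime ideal, this reduction is finitely presented
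\cite[Part~I, Th\'eor\`eme~3.4.6]{rg}. So $\bigoplus_l J_l/\pi J_l$ has finitely
many homogeneous generators. Their lifts generate each $J_l$ by successive
approximation, because the operators of order at most $l$ form a
$\pi$-adically complete module.
\end{proof}

\begin{lemma} \label{L:reduce}
Let $N$ be a finite projective $R(P)$-module with an integrable connection. Let
$N^+ \subseteq N$ be a finitely generated $\cD$-submodule with $KN^+ = N$.
Suppose that $\overline{N^+}$ has support of dimension at most $n$ in
$\Spec \overline{\cD}$. Then $H^i_\rho(P,N) = 0$ for $i \neq n$, and
\[
\dim H^n_\rho(P,N) = \dim_{k(\xi)} \overline{N^+} \otimes_{k[\xi]} k(\xi) < \infty.
\]
\end{lemma}
\begin{proof}
Put $\cD_K = \cD[1/\pi]$. The maps
$b \otimes v \mapsto b \otimes \theta_j v - b\theta_j \otimes v$ are commuting
endomorphisms of the finite projective $\cD_K$-module $\cD_K \otimes_{R(P)} N$.
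When this module is identified with $N[\lambda]$, they become
$\theta_j - \lambda_j$. So their Koszul complex resolves $N$, and its extension
to $\cE(P)$ is the complex computing $H^*_\rho(P,N)$.

Let $F_\bullet \to N^+$ be a resolution as in Lemma~\ref{L:RG}. Then
$F_\bullet[1/\pi]$ is homotopy equivalent to this Koszul complex. Hence
$H^{n-i}_\rho(P,N) = H_i(\cE(P)^\circ \otimes_{\cD} F_\bullet)[1/\pi]$.

Modulo $\pi$, the complex $\cE(P)^\circ \otimes_{\cD} F_\bullet$ resolves the
localization $G$ of $N^+/\pi$. The module $G$ is flat over $\cO/\pi$. It is then
flat over $\cH_\rho^\circ/\pi$, whose finitely generated ideals are extended
from $\cO/\pi$. Its reduction is $\overline{N^+} \otimes_{k[\xi]} k(\xi)$, which
has finite dimension $d$ by the hypothesis on the support. Now $G$ is finitely
generated over a finitely generated $\cH_\rho^\circ/\pi$-algebra, and the
elements of $\gm$ are nilpotent modulo $\pi$. So each generator of this algebra
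satisfies a monic equation on $G$. Thus $G$ is finite and flat over the local
ring $\cH_\rho^\circ/\pi$, hence free of rank $d$.

Lifting a basis gives a map
$(\cH_\rho^\circ)^d \to \cE(P)^\circ \otimes_{\cD} F_\bullet$ whose cone is acyclic
modulo $\pi$. The terms of the cone are $\pi$-adically complete and
torsion-free, so the cone is acyclic.
\end{proof}

The hypothesis on the support is checked by a growth estimate in the manner of
Bernstein \cite{bernstein}. This is where we need $P \subset \inte(S)$.

\begin{lemma} \label{L:growth}
Let $M^+ \subseteq M(P)$ be the $\cD$-submodule generated by a basis of $M$. Then
$\overline{M^+}$ has support of dimension at most $n$.
\end{lemma}
\begin{proof}
Use the basis to define norms on $M$ and $M(P)$. Choose finitely many generators
of the $k$-algebra $\overline{\cD}$, and lift them to operators with Laurent
polynomial coefficients. These act on $M$ with norms at most some $C > 1$.
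Let $v$ be the result of applying a product of at most $l$ of them to a basis
vector, so that $|v|_S \leq C^l$.

There is $\epsilon>0$ such that $|t^u|_P \leq e^{-\epsilon\|u\|}|t^u|_S$ for all
$u$. So the sum of the terms of $v$ with $\|u\| > \epsilon^{-1} l \log C$ has
$P$-norm less than $1$, and lies in $\gm M^+$. The class of $v$ in
$\overline{M^+}$ is thus represented by an element of $M^+ \cap W_l$, where $W_l$
is a $K$-vector space of dimension $O(l^n)$ independent of $v$. Elements of
$M^+$ which are linearly dependent over $K$ have linearly dependent reductions.
Hence the classes of all such $v$ span a space of dimension $O(l^n)$, as
required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:generic}]
Lemmas~\ref{L:reduce} and~\ref{L:growth} give the vanishing and the finiteness.
Put $H = H^n_\rho(P,M)$ and $H(r) = H^n_\rho(r,M)$. These are
finite-dimensional cokernels of maps of Banach spaces, so they are Banach
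modules over $\cE(P)$ and $\cE(r)$ respectively. For $r \in P$, we have
$H(r) = \cE(r) \otimes_{\cE(P)} H$.

The $t_j$ act on $H$ by commuting bijections, semilinear for isometric
automorphisms of $\cH_\rho$. Apply the slope decomposition of difference modules
\cite[\S 14.4]{kedlaya-book} to each $t_j$ in turn. We get a finite
decomposition $H = \bigoplus_{r \in \RR^n} H_r$ such that the operators $t^u$ on
$H_r$ have norms $O(|t^u|_r)$. Their norms are also $O(|t^u|_P)$, so $H_r = 0$
unless $r \in P$.

The action on $H_r$ extends to $\cE(r)$, so $H(r)$ surjects onto $H_r$.
Conversely, the map $H \to H(r)$ has dense image, so is surjective. It kills
$H_{r'}$ for $r' \neq r$, because $t^u$ has norm $O(|t^u|_r)$ on $H(r)$. Hence
$H(r) \cong H_r$.
\end{proof}

\begin{defn}
For $\rho$ admissible, let $\nu_\rho$ be the locally finite measure on
$\inte(S)$ with mass $\dim H^n_\rho(r,M)$ at each $r$. By
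Theorem~\ref{T:generic}, $\dim H^n_\rho(P,M) = \nu_\rho(P)$.
\end{defn}

\section{The index at a clean point}

We now compare $\nu_\rho$ with $\mu_{\sigma(\rho)}$ locally.

\begin{theorem} \label{T:local}
Let $\rho > 1$. Suppose that $M$ is clean on a neighborhood of $r \in \inte(S)$.
\begin{enumerate}
\item[(a)]
We have $\nu_\rho(\{r\}) = \mu_{\sigma(\rho)}(\{r\})$.
\item[(b)]
If $f_m(r) > \sigma(\rho)$, then $C(r,K\langle \pi\lambda \rangle)$ is acyclic.
\end{enumerate}
\end{theorem}

The proof takes two lemmas, for which we fix the following setup.

\begin{hypothesis} \label{H:local}
Keep the hypotheses of Theorem~\ref{T:local}, and rescale the $t_j$ so that
$r=0$. Take $E = E_0$ in Notation~\ref{N:gauss}, so that $\overline{E} = k(t)$.
Put $g_i = f_i'(0,\cdot)$. For $\rho' > 1$, put
$I(\rho') = \{i: f_i(0) = \sigma(\rho')\}$, and list the symbols of level $\rho'$
in any order as $\xi^{(i)}$ for $i \in I(\rho')$. Let $k'$ be a finite extension
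of $k(t)$ containing the coordinates of the symbols of all levels.
\end{hypothesis}

\begin{lemma} \label{L:valuations}
Under Hypothesis~\ref{H:local}, let $w$ be a discrete valuation on $k'$ which is
trivial on $k$. Then for each $\rho'>1$ we have an equality of multisets
\[
\{ -\min_j w(\xi^{(i)}_j): i \in I(\rho')\} = \{ g_i(w(t)): i \in I(\rho') \}.
\]
\end{lemma}
\begin{proof}
Write $\Pi = \sum a_l (\pi' T)^l$ with $\max_l |a_l|_0 = 1$. Extend $w$ to $k'(c)$
as a Gauss valuation. By Lemma~\ref{L:cyclic}(c), the nonzero roots of
$\sum \overline{a}_l X^l$ have valuations $\min_j w(\xi^{(i)}_j)$.

We realize $w$ as the tangent direction of a path of Gauss points. Identify the
completion of $k'$ with $k''((z))$, where $k'' \supseteq k$ and $w(z) = 1$.
Let $L$ be a complete algebraically closed extension of $K$ whose residue field
contains $k''$. Fix a large integer $q$. Let $\gamma_j \in L^\circ[z^{\pm 1}]$ be
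obtained by lifting the nonzero terms of degree less than $w(t_j)+q$ in the
expansion of $t_j$. For small $\epsilon>0$, choose $z_\epsilon \in L$ with
$|z_\epsilon| = e^{-\epsilon}$. Then $\gamma(z_\epsilon)$ is a point above
$\epsilon w(t)$. Let $y_\epsilon$ be the point attached by
Notation~\ref{N:gauss}, over $L$, to $x = \gamma(z_\epsilon)$ and
$\delta = q\epsilon$.

Let $b \in R(S)$ be a coefficient of some $a_l$. If $|b|_0 < 1$, then
$|b(y_\epsilon)|$ stays below a constant less than $1$ as $\epsilon \to 0$. If
$|b|_0 = 1$, we claim that
\[
\log |b(y_\epsilon)| = -\epsilon w(\overline{b})
\qquad (\text{$\epsilon$ small}).
\]
By the first case, we may replace $b$ by a Laurent polynomial with the same
reduction. Substituting $t_j = \gamma_j(z)(1+z^q h_j)$ turns $b$ into a Laurent
series in $z$ with coefficients in $L^\circ[h_1,\dots,h_n]$ and finitely many
negative terms. For $q$ large, its reduction has order $w(\overline{b})$. The
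leading coefficient of this reduction is a nonzero constant, so the
corresponding term dominates when $|z|$ is close to $1$. This proves the claim.

Now compare Newton polygons, using Lemma~\ref{L:cyclic}(b) at $y_\epsilon$. For
small $\epsilon$, the multiset $\{f_i(y_\epsilon): i \in I(\rho')\}$ consists of
the numbers $\sigma(\rho') - \epsilon \min_j w(\xi_j^{(i)})$. On the other hand,
cleanness gives
$f_i(y_\epsilon) = f_i(\epsilon w(t)) = \sigma(\rho') + \epsilon g_i(w(t))$.
\end{proof}

\begin{lemma} \label{L:decompose}
Under Hypothesis~\ref{H:local}, there is a decomposition $M(0) = N \oplus N'$ of
modules with connection such that $N \otimes E = V^{\leq \rho}$, and such that the
Koszul complex of the $\theta_j - \lambda_j$ on $B \hot N'$ is acyclic both for
$B = K\langle \pi\lambda \rangle$ and for $B = \cH_\rho$.
\end{lemma}
\begin{proof}
We descend through the finitely many $\rho' > \rho$ with $I(\rho') \neq \emptyset$.
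Suppose that $N$ is a direct summand of $M(0)$ with $N \otimes E = V^{\leq \rho'}$.
We must split off an acyclic summand, leaving one which spans $V^{<\rho'}$.

Let $Z \subseteq \Spec k[t^{\pm 1},\xi]$ be the closure of the set of points
defined by the symbols of level $\rho'$. Then $Z$ does not meet the locus
$\xi = 0$. Otherwise, some divisorial valuation $w$ of $k'$ would satisfy
$w(t) = 0$ and $\min_j w(\xi^{(i)}_j) > 0$ for some $i$, contrary to
Lemma~\ref{L:valuations}. So there is an operator $a = \sum_j b_j \pi'\theta_j$,
with $b_j \in R(0)^\circ[\pi'\theta]$, whose reduction equals $1$ on $Z$.

Let $\Lambda$ be a stable lattice in $V^{\leq \rho'}$. Then $a(1-a)$ is
topologically nilpotent on $\Lambda$, and hence on the complete
$R(0)^\circ[\pi'\theta]$-module $N \cap \Lambda$. Lemma~\ref{L:split} gives
$N \cap \Lambda = N_0 \oplus N_1$. By Lemma~\ref{L:cyclic}(a), $N_0$ spans
$V^{<\rho'}$.

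Put $\varpi = \pi'/\pi \in \gm$. The operators $\pi'(\theta_j - \lambda_j)$
preserve $B^\circ \hot N_1$ and are congruent to $\pi'\theta_j$ modulo $\varpi$.
In the commutative ring $R(0)^\circ[\pi'\theta]/\varpi$, the ideal generated by the
$\pi'\theta_j$ contains $a$, which acts invertibly on $N_1$. So the Koszul
complex on $B^\circ \hot N_1$ is acyclic modulo $\varpi$, and hence acyclic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:local}]
Take $N$ as in Lemma~\ref{L:decompose}. In case (b) we have $N=0$ by
\eqref{eq:young}, and we are done.

For (a), let $N^+$ be the $\cD$-submodule generated by finitely many generators
of $N$, where $\cD$ is formed for $P = \{0\}$. By Definition~\ref{D:symbols},
$\Lambda = E^\circ N^+$ is a stable lattice in $V^{\leq \rho}$. Thus $N^+$ is open
and bounded in $N$. Since $E^\circ$ is the completion of a localization of
$R(0)^\circ$, we have $\overline{N^+} \otimes k(t) = \overline{\Lambda}$. An element of
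$\cD$ which kills $\overline{\Lambda}$ is topologically nilpotent on $\Lambda$, and
so on $N^+$. Therefore every component $Z$ of the support of $\overline{N^+}$ is
dominant and generically finite over the torus. Let $\ell_Z$ be the length of
$\overline{N^+}$ at the generic point of $Z$. By Lemmas~\ref{L:reduce}
and~\ref{L:decompose},
\begin{equation} \label{eq:degree}
\nu_\rho(\{0\}) = \sum_Z \ell_Z \deg(\xi: Z \to \mathbb{A}^n),
\end{equation}
where a map which is not dominant has degree $0$. Each $Z$ other than the locus
$\xi = 0$ accounts for $\ell_Z [k(Z):k(t)]$ symbols of level $\rho$.

Put $g_i^+ = \max\{g_i,0\}$. Choose a projective toric variety on which all the
$D_{g_i}$ and $D_{g_i^+}$ are defined. Choose a normal projective model $Y$ of
$k'$ which maps to it, and on which every symbol defines morphisms
\[
(1:\xi^{(i)}_1:\cdots:\xi^{(i)}_n): Y \to \PP^n, \qquad
(\xi^{(i)}_1:\cdots:\xi^{(i)}_n): Y \to \PP^{n-1}.
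\]
The pullbacks of the hyperplane classes are represented by Cartier divisors
$D_i^+$ and $D_i$, whose orders along $w$ are
$\max\{0, -\min_j w(\xi^{(i)}_j)\}$ and $-\min_j w(\xi^{(i)}_j)$. Put
$e = [k':k(t)]$. By \eqref{eq:degree} and Lemmas~\ref{L:valuations}
and~\ref{L:sort},
\[
e\, \nu_\rho(\{0\}) = \sum_{i \in I(\rho)} ((D_i^+)^n)
= e \sum_{i \in I(\rho)} (D_{g_i^+}^n).
\]
For $\rho' > \rho$, the same two lemmas give
\[
e \sum_{i \in I(\rho')} (D_{g_i}^n) = \sum_{i \in I(\rho')} (D_i^n) = 0,
\]
because each $D_i$ comes from $\PP^{n-1}$. The directional derivative at $0$ of
$\max\{f_i,\sigma(\rho)\}$ is $g_i$, $g_i^+$ or $0$, according as $f_i(0)$ is
greater than, equal to or less than $\sigma(\rho)$. So (a) follows from
\eqref{eq:toric}.
\end{proof}

\section{The index formula}

To pass from Theorem~\ref{T:local} to a global statement, we need to know that
the index can change only through the boundary.

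\begin{lemma} \label{L:nearby}
Let $\rho>1$ and $r \in \inte(S)$.
\begin{enumerate}
\item[(a)]
If $C(r,K\langle \pi\lambda \rangle)$ is acyclic, then so is
$C(Q,K\langle \pi\lambda \rangle)$ for every polytope $Q$ in some neighborhood
of $r$.
\item[(b)]
If $C(r,\cH_\rho)$ is acyclic, then so is $C(Q,\cO(W))$ for every polytope $Q$ in
some neighborhood of $r$ and every affinoid domain $W$ in some neighborhood of
$\eta_\rho$ in the Berkovich affine $n$-space.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (b); the proof of (a) is the same, with polynomials in $\lambda$ in place
of rational functions. As in Lemma~\ref{L:reduce}, $C(r,\cH_\rho)$ is a bounded
complex of finite free left $\cE(r)$-modules. Being acyclic, it has a
contracting homotopy given by right multiplication by matrices over $\cE(r)$.
Approximate this homotopy by an operator $h$ whose entries are finite sums of
terms $a(\lambda)t^u$ with $a \in K(\lambda)$. Then approximate the differential
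$d$ by an operator $d'$ with Laurent polynomial coefficients, in the norm
$|\cdot|_S$. We may arrange that
\[
|d'h + hd' - 1| < 1, \qquad |d-d'|_S\, |h| < 1.
\]

The entries of $h$ and of $d'h+hd'-1$ involve finitely many terms
$a(\lambda)t^u$. Such a term acts by
$b t^v \mapsto b\, a(\lambda-v) t^{u+v}$. For a nonzero polynomial $q$, we have
$|\partial^\alpha q/\alpha!| < |q|$ for all $\alpha \neq 0$ at $\eta_\rho$, and hence
near $\eta_\rho$. So near $\eta_\rho$ we have $|a(\lambda-v)| = |a(\lambda)|$ for all
$v \in \ZZ^n$. Each of our terms therefore acts on $\cO(W) \hot R(Q)$, with norm
at most $|t^u|_Q \sup_W |a|$. By continuity, both inequalities persist for $Q$
near $r$ and $W$ near $\eta_\rho$. Then $dh+hd$ is an automorphism of
$C(Q,\cO(W))$ which is homotopic to zero.
\end{proof}

\begin{lemma} \label{L:perfect}
Let $B = \cO(W)$ for a strictly affinoid domain $W$ in affine $n$-space. Suppose
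that each point of $\partial P$ has a neighborhood such that $C(Q,B)$ is acyclic
for all polytopes $Q$ in it. Then $C(P,B)$ is homotopy equivalent, by bounded
maps, to a bounded complex of finite projective $B$-modules.
\end{lemma}
\begin{proof}
For small $\epsilon$, the polytope $P_\epsilon$ is the union of $P$ and finitely
many polytopes, each contained in one of the given neighborhoods. By Tate's
acyclicity theorem for this covering, the restriction
$C(P_\epsilon,B) \to C(P,B)$ is a quasi-isomorphism. In each degree it is diagonal
in orthonormal bases of monomials, with entries tending to $0$, so it is
completely continuous. By Kiehl's form of the Cartan--Serre argument
\cite[\S 2]{kiehl}, the cohomology of $C(P,B)$ is finitely generated.

Since $B$ is regular of finite dimension, there is a quasi-isomorphism to
$C(P,B)$ from a bounded complex of finite projective modules. Its cone is a
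bounded exact complex of direct summands of orthonormalizable Banach
$B$-modules. By the open mapping theorem, the cone is contractible.
\end{proof}

\begin{theorem} \label{T:twisted}
Suppose that $M$ is clean on a neighborhood of $\partial P$. Then for every
admissible $\rho$,
\[
\dim H^n_\rho(P,M) = n! \sum_{i=1}^m \MA(\max\{f_i,\sigma(\rho)\})(P).
\]
\end{theorem}
\begin{proof}
By Lemma~\ref{L:frobenius}, it is enough to show that
$\Delta(\rho) = \nu_\rho(P) - \mu_{\sigma(\rho)}(P)$ vanishes for all $\rho>1$. For
$\rho$ large, $\theta_1 - \lambda_1$ is invertible and the functions
$\max\{f_i,\sigma(\rho)\}$ are constant, so $\Delta(\rho) = 0$. It remains to prove
that $\Delta$ is locally constant.

By Theorem~\ref{T:local}(a), the function $\Delta$ is unchanged if we replace $P$
by $P_\epsilon$ for small $\epsilon$. Given $\rho$, we may thus assume that
$\partial P$ contains no $\sigma(\rho)$-vertex and no atom of $\nu_\rho$. By
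Lemma~\ref{L:mu constant}, $\mu_{\sigma(\rho')}(P)$ is constant for $\rho'$ near
$\rho$.

By Theorem~\ref{T:generic}, $C(r,\cH_\rho)$ is acyclic for all $r \in \partial P$.
By Lemma~\ref{L:nearby}(b) and the compactness of $\partial P$,
Lemma~\ref{L:perfect} applies to some connected strictly affinoid neighborhood
$W$ of $\eta_\rho$. All fibers of $C(P,\cO(W))$ then have the same Euler
characteristic. For $\rho'$ near $\rho$, the point $\eta_{\rho'}$ lies in $W$, and
the fiber there has Euler characteristic $(-1)^n \nu_{\rho'}(P)$. So
$\nu_{\rho'}(P)$ is also constant near $\rho$.
\end{proof}

When $M$ is elliptic, the twist can be removed.

\begin{theorem} \label{T:elliptic}
Let $M$ be a free $R(S)$-module of rank $m$ with an integrable connection, and
let $P \subset \inte(S)$ be a polytope. Suppose that $M$ is elliptic on a
neighborhood of $\partial P$. Then $H^i(P,M) = 0$ for $i \neq n$, and
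\[
\dim_K H^n(P,M) = n! \sum_{i=1}^m \MA(f_i)(P).
\]
\end{theorem}
\begin{proof}
If $p>0$, the iterates of $\psi$ carry any positive number to infinity. So by
Lemma~\ref{L:frobenius} we may assume that $f_m > \kappa$ on $\partial P$; this is
automatic if $p=0$. Choose $\rho>1$ with $f_m > \sigma(\rho)$ on $\partial P$, and
put $B = K\langle \pi\lambda \rangle$. By Theorem~\ref{T:local}(b) and
Lemma~\ref{L:nearby}(a), Lemma~\ref{L:perfect} applies to $C(P,B)$.

For $u \in \ZZ^n$, the map $v(\lambda) \mapsto t^u v(\lambda-u)$ is an automorphism
of $C(P,B)$ which is semilinear for translation by $u$. So the locus where a
cohomology module of $C(P,B)$ fails to be locally free is a proper Zariski closed
subset of the polydisc $|\lambda| \leq \rho$, stable under $\ZZ^n$. Every orbit of
$\ZZ^n$ is Zariski dense, because a nonzero analytic function on a closed disc
has only finitely many zeros. So this locus is empty.

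The cohomology modules are thus projective, and their formation commutes with
passage to fibers. Comparing the fibers at $0$ and at $\eta_\rho$ gives
$\dim H^i(P,M) = \dim H^i_\rho(P,M)$ for all $i$. By Theorems~\ref{T:generic}
and~\ref{T:twisted}, this is $0$ for $i \neq n$ and $\mu_{\sigma(\rho)}(P)$ for
$i=n$. Finally, $\mu_{\sigma(\rho)}(P) = \mu_0(P)$ by Lemma~\ref{L:boundary}.
\end{proof}

For $n=1$, the measure $\MA(f)$ is the second derivative of $f$, and
Theorem~\ref{T:elliptic} is the formula of Robba and Young.

\section{Applications to exponentials and isocrystals} \label{S:applications}

\begin{notation}
For a nonzero Laurent polynomial $g$, let $Me^g$ denote $M$ with the operators
$\theta_j + \theta_j(g)$, and put $h_g(r) = \log(|g|_r/\omega)$. Call $g$
\emph{nondegenerate} at $r$ if $\max_j |\theta_j(g)(x)| = |g|_r$ for all points
$x$ above $r$. This is Kouchnirenko's condition that the initial form of $g$ at
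$r$ have no critical point on the torus.
\end{notation}

\begin{cor} \label{C:exp}
Let $M$ be arbitrary. Suppose that, on a neighborhood of $\partial P$, the
polynomial $g$ is nondegenerate and $h_g > f_1$. Then $Me^g$ is elliptic there,
with all its invariants equal to $h_g$. Consequently,
\[
\dim H^n(P,Me^g) = m\, n! \MA(h_g)(P),
\]
and the other cohomology groups vanish.
\end{cor}
\begin{proof}
Let $x$ lie above a point $r$ of the neighborhood. The Taylor coefficients of a
fundamental solution of $M$ at $x$ are bounded by those at the generic point, so
$f_1(x) \leq f_1(r)$. For $\delta > f_1(r)$, the connection $Me^g$ on
$U(x,\delta)$ is thus a sum of $m$ copies of the connection with solution
$\exp(g(x)-g)$. By nondegeneracy, $g(x)-g$ maps $U(x,\delta)$ onto the open disc
of radius $|g|_r e^{-\delta}$, and is an isomorphism on some coordinate line
through $x$. So this solution converges if and only if $\delta \geq h_g(r)$. This
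proves the first assertion. The second follows from Theorem~\ref{T:elliptic} and
Lemma~\ref{L:boundary}.
\end{proof}

This makes Theorem~\ref{T:generic} effective, uniformly in $\rho$.

\begin{cor} \label{C:bound}
Let $M$ be arbitrary, and let $P$ be a product of intervals with
$P_\epsilon \subset \inte(S)$. Let $d$ be a positive integer, invertible in $k$,
such that $d\epsilon > \max_{P_\epsilon} f_1$. Then for every admissible $\rho$,
\[
\dim H^n_\rho(P,M) \leq m (2d)^n.
\]
\end{cor}
\begin{proof}
Put $g = \sum_j (a_j t_j^d + b_j t_j^{-d})$, where each of the $2n$ terms has
$P$-norm slightly less than $\omega$. Then $\exp(g)$ converges over $P$, so $M$ and
$Me^g$ are isomorphic there. Near $\partial P_\epsilon$ we have $h_g > f_1$.
Moreover, $g$ is nondegenerate there, because $a_jt_j^d$ and $b_jt_j^{-d}$ never
both have absolute value greater than $\omega$. By Theorems~\ref{T:generic}
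and~\ref{T:twisted}, Corollary~\ref{C:exp} and Lemma~\ref{L:boundary},
\[
\dim H^n_\rho(P,M) \leq \dim H^n_\rho(P_\epsilon,Me^g)
= m\, n! \MA(\max\{h_g,\sigma(\rho)\})(P_\epsilon).
\]
The subgradients of $\max\{h_g,\sigma(\rho)\}$ lie in the set
$\{u: \sum_j |u_j| \leq d\}$, which has volume $(2d)^n/n!$.
\end{proof}

Now suppose that $p>0$, that $0 \in \inte(S)$, and that $f_1(0) = 0$. Then $M$
defines an overconvergent isocrystal on the torus $\mathbb{G}_{m,k}^n$, whose
rigid cohomology is the direct limit of the groups
$H^*([-\epsilon,\epsilon]^n,M)$ as $\epsilon \to 0$. Near $0$, each $f_i$ is a
difference of support functions of polytopes. It is thus the support function
of a virtual polytope $\Delta_i$, with $\vol(\Delta_i) = \MA(f_i)(\{0\})$.

\begin{cor} \label{C:isocrystal}
In this situation, suppose that $M$ is elliptic on a punctured neighborhood of
$0$. Then its rigid cohomology is concentrated in degree $n$, and has dimension
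$n! \sum_i \vol(\Delta_i)$.
\end{cor}
\begin{proof}
For all small $\epsilon$, Theorem~\ref{T:elliptic} gives this answer for
$[-\epsilon,\epsilon]^n$. The transition maps on $H^n$ have dense image, so they
are isomorphisms.
\end{proof}

Take a nondegenerate Laurent polynomial over $k$ whose Newton polytope contains
$0$ in its interior. For the associated Dwork isocrystal of rank one,
Corollary~\ref{C:isocrystal} is the volume formula of Adolphson and Sperber
\cite{as}, in rigid cohomology. The corollary needs no Frobenius structure.

\begin{remark} \label{R:needed}
Without cleanness, the functions $f_i$ do not determine $\nu_\rho$. Take $n=2$,
$p \neq 2$ and $\rho>1$. Let $S$ be a small neighborhood of $0$, and let
$M = R(S)e^g$ with
\[
g = \pi^{-1} t_2 (t_1 + a + t_1^{-1}), \qquad a \in \{0,2\}.
\]
Since $\theta_2(g) = g$, we have $f_1(r) = \sigma(\rho) + |r_1| - r_2$ for both
values of $a$. By Lemma~\ref{L:reduce} with $N^+ = R(0)^\circ$, the mass
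$\nu_\rho(\{0\})$ is the degree of the map
\[
(t_1,t_2) \mapsto (t_2(t_1 - t_1^{-1}),\ t_2(t_1 + a + t_1^{-1})).
\]
This is $2 = \mu_{\sigma(\rho)}(\{0\})$ for $a=0$, but it is $1$ for $a=2$.
\end{remark}

\section{Other questions}

Theorem~\ref{T:elliptic} says nothing about untwisted cohomology when $f_m$
vanishes somewhere on $\partial P$. For $n=1$, that case is governed by the
$p$-adic exponents of Christol and Mebkhout \cite{cm}.

\begin{question}
Suppose that $M$ is clean, but not elliptic, near $\partial P$. Under what
conditions on exponents is the overconvergent de Rham cohomology of $M$ over $P$
finite-dimensional, with Euler characteristic $(-1)^n \mu_0(P)$?
\end{question}

\begin{question}
Suppose that $p>0$ and that $M$ is arbitrary. By Corollary~\ref{C:bound}, the
integers $\nu_\rho(P)$ are bounded as $\rho \to 0$. Are they eventually constant?
\end{question}

\end{document}
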